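\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}

\newcommand{\kk}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bz}{\underline{z}}
\newcommand{\bt}{\underline{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

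\title{Gorenstein liaison classes have uniformly bounded diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a standard graded Gorenstein algebra over an infinite field. We prove that any two homogeneous ideals of height at least three in the same even Gorenstein liaison class are joined by at most $54$ homogeneous $G$-links. If $R$ is a polynomial ring, every homogeneous Cohen--Macaulay ideal of height at least three is joined to a complete intersection by at most $27$ such links. No bounds of this kind hold in height two, or if the number of generators of the linking ideals is restricted.
\end{abstract}

\maketitle

\section{Introduction}

Much of the work on Gorenstein liaison has been driven by a problem of Kleppe, Migliore, Mir\'o-Roig, Nagel and Peterson \cite{KMMNP}: is every homogeneous Cohen--Macaulay ideal of a polynomial ring \emph{glicci}, that is, joined to a complete intersection by a chain of $G$-links? Positive answers have been published for standard determinantal ideals and their generalizations \cite{KMMNP,Gorla}, for Gorenstein ideals \cite{CDH}, and for small sets of general points in $\mathbb P^3$ \cite{Har,EHS}. Generically Gorenstein Cohen--Macaulay ideals become glicci once the ambient projective space is enlarged \cite{MN13}. For monomial ideals we mention the following.
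\begin{enumerate}
\item (Migliore--Nagel \cite{MN02}, Nagel--R\"omer \cite{NR}) Cohen--Macaulay Borel-fixed ideals, and Stanley--Reisner ideals of weakly vertex decomposable complexes, are glicci.
\item (Huneke--Ulrich \cite{HU}) Artinian monomial ideals are glicci after localization. Mudrak \cite{Mud} found homogeneous links for a large class of them.
\item (Mantero--Nguyen \cite{MaN}) If $J$ is the Stanley--Reisner ideal of a matroid and $N$ is a squarefree monomial, then $J^{(\ell)}:N$ is glicci after localization.
\end{enumerate}
The proofs of (1)--(3) simplify the ideal a little at a time, so the chains they produce grow with the ideal. This is the pattern of Gaeta's theorem in height two, where the growth is unavoidable. One may ask whether it belongs to the nature of Gorenstein liaison.

\begin{Question}\label{Q}
If two ideals lie in the same Gorenstein liaison class, how many links are needed to join them?
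\end{Question}

Our first main result says that, from height three on, an absolute constant suffices. The ideals need not be Cohen--Macaulay, and the ambient ring need not be regular.

\begin{Theorem}[Theorem \ref{Diameter}]\label{A}
Let $R$ be a standard graded Gorenstein algebra over an infinite field, and let $I,I'$ be homogeneous unmixed ideals of height $c\geq3$. If $I$ and $I'$ are evenly $G$-linked, then they are joined by at most $54$ homogeneous $G$-links. Hence every Gorenstein liaison class of height at least three has diameter at most $55$.
\end{Theorem}

The same method answers the problem of \cite{KMMNP} with a uniform bound.

\begin{Theorem}[Theorem \ref{Glicci}]\label{B}
Let $R$ be a polynomial ring over an infinite field. Every homogeneous Cohen--Macaulay ideal of $R$ of height $c\geq 3$ is joined to a complete intersection by at most $27$ homogeneous $G$-links.
\end{Theorem}

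In particular, no localization is needed in (2) and (3), and the number of links there depends neither on the matroid nor on $\ell$. Both theorems fail for $c=2$. They also fail in every height if the number of generators of the linking ideals is bounded, for instance if one links by complete intersections (Proposition \ref{Sharp}). We have not tried to optimize the constants, and the links we construct are in general not geometric.

Our approach is to pass from ideals to modules, where one has direct sums. Links of modules by self-dual modules were studied by Nagel \cite{Nagel}; we use a version with symmetric forms. The direct sum of any number of links is a single link. So all the steps of a long chain can be performed at once, as in Heller's criterion for equality in a Grothendieck group \cite{Heller}. The difficulty is to return to ideals in a bounded number of steps. We encode a module $M$ by the kernel of a surjection onto $M$ from a fixed ideal with many generators. We then realize a link of modules by adding a correction term to the inverse system of a fixed Gorenstein ideal. The correction has the wrong degree, so this would only give links in the localization, a difficulty that also affects the lifts in \cite{HU,MaN}. We overcome it by making the two terms entries of a $2\times2$ symmetric matrix, whose rows can be given different degrees.

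Section \ref{Sec2} collects facts on liaison and duality. Section \ref{Sec3} lifts links of modules to links of ideals, and Section \ref{Sec4} contains the proofs of the main results.

\section{Preliminaries}\label{Sec2}

Throughout, $\kk$ is an infinite field, $R$ is a standard graded Gorenstein $\kk$-algebra with homogeneous maximal ideal $\m$, and
$$c\geq3,\qquad d=\dim R-c\geq0 .$$
All ideals and modules are graded and finitely generated. Homomorphisms have degree zero unless we say otherwise. An ideal $G$ is called Gorenstein, or Cohen--Macaulay, if $R/G$ is. We refer to \cite{BH} and \cite{KMMNP} for background.

\begin{Definition}
Proper unmixed ideals $I,J$ of height $c$ are \emph{$G$-linked by} a Gorenstein ideal $G\subseteq I\cap J$ of height $c$ if $G:I=J$ and $G:J=I$. We write $\dist(I,J)$ for the least length of a chain of $G$-links from $I$ to $J$. The ideals are \emph{evenly $G$-linked} if some such chain has even length.
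\end{Definition}

If $I$ is unmixed of height $c$ and $G\subsetneq I$ is Gorenstein of height $c$, then $I$ is $G$-linked to $G:I$, and $G:I$ is Cohen--Macaulay if $I$ is \cite{PS}. We will use the classical basic double link.

\begin{Lemma}\label{BDL}
Let $K$ be unmixed of height $c$, let $\Gamma\subseteq K$ be generated by a regular sequence of length $c-1$, and let $u$ be a form of positive degree that is regular on $R/\Gamma$. Then $\Gamma+uK$ is unmixed, and it is joined to $K$ by two links.
\end{Lemma}

\begin{proof}
The ring $R/(\Gamma+uK)$ is an extension of $R/(\Gamma,u)$ by a shift of $R/K$, so it is unmixed. If $w\in\m K$ is a form regular on $R/\Gamma$, then $(\Gamma,w):K=(\Gamma,uw):(\Gamma+uK)$.
\end{proof}

Any finite collection of modules of dimension at most $d$ is annihilated by a complete intersection of height $c$. So there are $d$ linear forms, forming a regular sequence in $R$, such that all these modules are finite over the polynomial ring $A$ that the forms generate. For the rest of this section and in Section \ref{Sec3} we fix such a ring $A$. The ring $\overline R=R/A_+R$ is Gorenstein of dimension $c$, and we denote its $a$-invariant by $\alpha$.

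A sequence of forms of positive degree is \emph{admissible} if its image in $\overline R$ is a regular sequence. If $t_1,\ldots,t_c$ is admissible, then $R$ is a free module over the polynomial ring $A[t_1,\ldots,t_c]$. If $R/\fb$ is finite over $A$, then $\fb\overline R$ contains all forms of degree at least some $n_0$. By prime avoidance, every admissible sequence of length less than $c$ can then be extended by an element of $\fb$ of any prescribed degree $\geq n_0$.

An $R$-module that is finite over $A$ is called \emph{pure} if it is torsion-free over $A$, and \emph{CM} if it is free over $A$. The zero module is allowed. When $R/I$ is nonzero and finite over $A$, these conditions say that $I$ is unmixed, respectively Cohen--Macaulay, of height $c$. We put $M^*=\Hom_A(M,A)$, an $R$-module. A \emph{functional} on an $R$-module is an $A$-linear map to $A$. It has degree $\gamma$ if it lowers degrees by $\gamma$.

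\begin{Definition}
A \emph{form of degree $\gamma$} on an $R$-module $Q$ is a symmetric $A$-bilinear map $\beta:Q\times Q\to A$ such that $\beta(ra,b)=\beta(a,rb)$ for $r\in R$, and $\beta(Q_i,Q_j)\subseteq A_{i+j-\gamma}$. We write $U^\perp$ for the orthogonal of a submodule $U$, and $\rad\beta=Q^\perp$. A \emph{self-dual module of degree $\gamma$} is a CM module $E$ with a form $\la\,,\,\ra$ of degree $\gamma$ that induces an isomorphism $E\cong E^*(-\gamma)$.
\end{Definition}

If $E$ is self-dual and $E/U$ is pure, then $E/U^\perp$ is pure and $U^{\perp\perp}=U$. If $C$ is CM, then $C\oplus C^*(-\gamma)$ is self-dual of degree $\gamma$ under the hyperbolic form.

For a CM module, $M^*$ is a shift of the canonical dual. Hence a nonzero CM module $R/G$ is self-dual exactly when $G$ is Gorenstein. In that case the form is $(a,b)\mapsto F_G(ab)$ for a functional $F_G$ on $R$, the orthogonal of $I/G$ is $(G:I)/G$, and every functional vanishing on $I\supseteq G$ equals $F_G(a\,\cdot\,)$ for some $a\in G:I$. The degree $\gamma(G)$ of $F_G$ is the socle degree of $\overline R/G\overline R$. It equals the regularity of $R/G$, so it does not depend on $A$. For an admissible sequence,
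\begin{equation}\label{CIdeg}
\gamma\big((h_1,\ldots,h_c)\big)=\deg h_1+\cdots+\deg h_c+\alpha .
\end{equation}

The next lemma produces all the self-dual objects needed in Proposition \ref{Six}.

\begin{Lemma}\label{Criterion}
Let $\beta$ be a form on $Q$, and let $D,D'\subseteq Q$ be submodules with $Q/D$ and $Q/D'$ CM. Let $\pi:D\to E$ and $\pi':D'\to E$ be homogeneous surjections, of any degree, onto a self-dual module. Assume:
\begin{enumerate}[\rm(a)]
\item $\beta(a,b)=\la\pi a,\pi'b\ra$ for all $a\in D$ and $b\in D'$;
\item every functional on $Q$ that vanishes on $D'$ is $\beta(a,\cdot\,)$ for some $a\in\ker\pi$, and every one that vanishes on $D$ is $\beta(b,\cdot\,)$ for some $b\in\ker\pi'$.
\end{enumerate}
Then $Q/\rad\beta$ is self-dual, $\rad\beta\subseteq\ker\pi\cap\ker\pi'$, and for every submodule $U\subseteq E$,
$$\pi^{-1}(U)^\perp=\pi'^{-1}(U^\perp),\qquad \pi'^{-1}(U)^\perp=\pi^{-1}(U^\perp).$$
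\end{Lemma}

\begin{proof}
Since $Q/D'$ is $A$-free, (b) gives $(\ker\pi)^\perp\subseteq D'$. The first formula then follows from (a), and the second follows by symmetry. Taking $U=E$ shows that $\rad\beta\subseteq\ker\pi\cap\ker\pi'$. By (a) and (b), the form identifies $\ker\pi/\rad\beta$ with $(Q/D')^*$, and $\ker\pi'/\rad\beta$ with $(Q/D)^*$. Thus $Q/\rad\beta$ is filtered by shifts of $(Q/D')^*$, $E$ and $Q/D$, so it is CM.

It remains to show that every functional $\lambda$ on $Q/\rad\beta$ is of the form $\beta(a,\cdot\,)$. As $(Q/D)^{**}=Q/D$, we may subtract some $\beta(a,\cdot\,)$ so that $\lambda$ vanishes on $\ker\pi'$. Now $\lambda|_{D'}$ factors through $E$. By (a) we may subtract some $\beta(a,\cdot\,)$ with $a\in D$ so that $\lambda$ vanishes on $D'$. Then (b) applies.
\end{proof}

\section{Lifting links of modules to links of ideals}\label{Sec3}

\begin{Definition}
If $E$ is self-dual of degree $\gamma$ and $E/U$ is pure, we say that $E/U$ and $E/U^\perp$, or any modules isomorphic to them, are \emph{linked in degree $\gamma$}. We write $M\approx_\gamma N$, and call this a \emph{double link}, if $M$ and $N$ are linked in degree $\gamma$ to one and the same module.
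\end{Definition}

The aim of this section is to convert each double link of modules into six $G$-links of ideals. The following proposition is the mechanism for doing so. Its third hypothesis is where $c\geq3$ enters. We write $\bz$ for a sequence $z_4,\ldots,z_c$, which is empty if $c=3$, and $\deg\bz$ for the sum of its degrees.

\begin{Proposition}\label{Six}
Let $G\subseteq L$ be proper ideals such that $R/G$ is self-dual and $R/L$ is pure. For $i=1,2$, let $E_i$ be self-dual, let $U_i\subseteq E_i$ be a submodule with $E_i/U_i$ pure, let $\pi_i:L\to E_i$ be a homomorphism with $\pi_i(G)=E_i$, and let $\Phi_i$ be a functional on $R$. Assume:
\begin{enumerate}[\rm(1)]
\item $\Phi_1$ and $\Phi_2$ have the same degree $\delta$, and $\Phi_i(ab)=\la\pi_ia,\pi_ib\ra$ for all $a\in G$ and $b\in L$;
\item $G\cap\pi_1^{-1}(U_1^\perp)=G\cap\pi_2^{-1}(U_2^\perp)$;
\item there is an admissible sequence $x,\bz$ in $G$ such that $\Phi_1,\Phi_2$ vanish on the ideal $(x,\bz)$, and $2\deg x+\deg\bz+\alpha\leq\gamma(G)$.
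\end{enumerate}
Then the ideals $K_i=\pi_i^{-1}(U_i)$ are unmixed of height $c$, and $\dist(K_1,K_2)\leq6$.
\end{Proposition}

\begin{proof}
The module $R/K_i$ is an extension of $R/L$ by $E_i/U_i$, so it is pure. Put $F=F_G$ and $\gamma=\gamma(G)$.

\smallskip
\emph{Step 1: links between modules with two generators.}
Let $Q=Re_1\oplus Re_2$ be free, with $\deg e_1-\deg e_2=\gamma-\delta$. Then
$$\beta_i(ae_1+be_2,\;a'e_1+b'e_2)=\Phi_i(aa')+F(ab'+a'b)$$
is a homogeneous form on $Q$. Apply Lemma \ref{Criterion} with $D=D'=Ge_1+Re_2$, and with both maps sending $ae_1+be_2$ to $\pi_i(a)$. Condition (a) holds by (1), since $F(G)=0$. Condition (b) holds because a functional vanishing on $D$ is $\beta_i(be_2,\cdot\,)$ for some $b\in R$. So $\widetilde E_i=Q/\rad\beta_i$ is self-dual, and $\rad\beta_i$ is contained in
$$V_i=K_ie_1+Re_2 .$$
We claim that the orthogonal of $V_i$ under $\beta_i$ is
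$$W=\big(G\cap\pi_i^{-1}(U_i^\perp)\big)e_1+(G:L)e_2 .$$
Clearly $W\subseteq V_i^\perp$. Conversely, let $ae_1+be_2\in V_i^\perp$. Pairing with $Re_2$ gives $a\in G$. Pairing with $(G\cap K_i)e_1$ gives $\pi_i(a)\in U_i^\perp$, because $\pi_i(G\cap K_i)=U_i$. Hence $\Phi_i(aK_i)=0$, and therefore $F(bK_i)=0$. As $K_i+G=L$, we get $b\in G:L$. This proves the claim.

By (2), $W$ does not depend on $i$. Since $Q/V_i$ is pure, the orthogonal of $W$ under $\beta_i$ is $V_i$.

\smallskip
\emph{Step 2: links between ideals.}
By (3), the ideal $(x,\bz)$ annihilates both modules $\widetilde E_i$. Choose a linear form $\lambda$ such that $\lambda,\bz$ is admissible, and put $x'=x\lambda^e$, where $e=\gamma-\alpha-2\deg x-\deg\bz\geq0$. Next choose forms $u,v$ that annihilate $\widetilde E_1$ and $\widetilde E_2$, such that $u,v,xx',\bz$ is admissible and $\deg u-\deg v=\gamma-\delta$. Consider the complete intersections
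$$D=(u,v,x,\bz)\ \supseteq\ D'=(u,v,x',\bz)\ \supseteq\ H=(u,v,xx',\bz).$$
Since $D/D^2$ is free over $R/D$, there is a homogeneous surjection $\rho_i:D\to\widetilde E_i$ with $u\mapsto e_1$, $v\mapsto e_2$ and $x,\bz\mapsto0$. Its restriction to $D'$ is also surjective.

In $B=R/(x,\bz)$, the module $(u,v)^2/(u,v)^3$ is free over $R/D$ with basis $u^2,uv,v^2$. The functionals $\Phi_i$ and $F$ vanish on $D$, because $D$ annihilates $\widetilde E_i$. So the rule
$$\Psi_i(a_1u^2+a_2uv+a_3v^2)=\Phi_i(a_1)+F(a_2)$$
defines a functional on $(u,v)^2B$. Its degree is $2\deg u+\delta=\deg u+\deg v+\gamma$. Since $B/(u,v)^2B$ is $A$-free, $\Psi_i$ extends to a functional of the same degree on $B$, which we regard as a functional on $R$. By \eqref{CIdeg} and the choice of $e$, the functional $F_H$ has this degree too. Thus
$$\Theta_i=F_H+\Psi_i$$
is homogeneous.

Apply Lemma \ref{Criterion} to the form $\Theta_i(ab)$ on $R$ and the maps $\rho_i$ and $\rho_i|_{D'}$. Condition (a) holds because $DD'\subseteq H$ and $\Psi_i(ab)=\beta_i(\rho_ia,\rho_ib)$ for $a,b\in D$. For (b), note that $H:D'=H+(x)$. So a functional vanishing on $D'$ is $F_H(rx\,\cdot\,)=\Theta_i(rx\,\cdot\,)$ for some $r\in R$, and $rx\in\ker\rho_i$. The same argument, with $x'$ in place of $x$, applies to functionals vanishing on $D$.

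It follows that $G_i=\{a\in R:\Theta_i(aR)=0\}$ is a Gorenstein ideal of height $c$. By the formulas of the lemma and Step 1, it links the preimage of $V_i/\rad\beta_i$ in $D$ to the preimage of $W/\rad\beta_i$ in $D'$. These are the proper ideals
$$\widehat K_i=uK_i+(v,x,\bz)\qquad\text{and}\qquad\widehat W=\{au+bv: ae_1+be_2\in W\}+(x',\bz).$$
As $\widehat W$ does not depend on $i$, we get $\dist(\widehat K_1,\widehat K_2)\leq2$.

\smallskip
\emph{Step 3.} The ideal $(v,x,\bz)$ annihilates $\widetilde E_i$, hence its quotient $Q/V_i$, so it lies in $K_i$. By Lemma \ref{BDL}, $\dist(K_i,\widehat K_i)\leq2$. In total, $\dist(K_1,K_2)\leq 2+2+2$.
\end{proof}

To apply the proposition to modules with many generators, we need a Gorenstein ideal $G$ with many generators of prescribed degrees, whose pairwise products are independent.

\begin{Construction}\label{Base}
Fix integers $n_0=n_1=0,n_2,\ldots,n_m$ and an admissible sequence $\bt=t_1,\ldots,t_c$ such that $\deg t_1,\deg t_2,\deg t_3$ are pairwise coprime. Put $\bz=t_4,\ldots,t_c$, let $\Lambda=R/(\bt)$, and let $S=\kk[t_1,t_2,t_3]$, with homogeneous maximal ideal $\n$.

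In every large degree, $S$ contains a monomial in any two of its three variables. So no prime of height one contains a whole graded piece of large degree. If the degree is a multiple of $\deg t_1\deg t_2\deg t_3$, then no homogeneous prime other than $\n$ does. Let $\nu$ be a large such multiple. By prime avoidance we can choose pairwise coprime forms $g_1,\ldots,g_m\in S$ with $\deg g_i=\nu+n_{i-1}-n_i$. We can then choose forms $f_1,\ldots,f_m\in S$ of degree $\nu$ such that any three of these $2m$ forms, not all among the $g_i$, form a regular sequence. Set
$$a_i=f_1\cdots f_i\,g_{i+1}\cdots g_m\quad(0\leq i\leq m),\qquad b_j=g_1\cdots g_{j-1}\,f_{j+1}\cdots f_m\quad(1\leq j\leq m).$$
Put $y=a_0$, $p=f_1$ and $s=\deg y$, so that $\deg a_i=s+n_i$. Finally, choose a form $q\in S$ that is regular on every $S/(f_i,g_j)$, with
\begin{equation}\label{qlarge}
\deg q\ \geq\ 6\max_i\deg a_i+\deg\bz+|\alpha| .
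\end{equation}
We define the following ideals of $R$:
\begin{gather*}
G=(a_0,\ldots,a_m,\;q^2b_1,\ldots,q^2b_m,\;\bz),\qquad \fc=(y,p,q,\bz),\\
L=G:\fc,\qquad L^+=(a_0,\ldots,a_m,q,\bz).
\end{gather*}
Let $P$ be the free $R$-module with basis $\eps_0,\ldots,\eps_m$, where $\deg\eps_i=s+n_i$.
\end{Construction}

\begin{Lemma}\label{BaseLemma}
In the setting of Construction \ref{Base}, the following hold.
\begin{enumerate}[\rm(1)]
\item $R/G$ is self-dual, and $\gamma(G)\geq\deg q$.
\item The sequence $y,p,q,\bz$ is admissible, $G\subseteq L\subseteq L^+\subseteq\fc$, and $L$ is a Cohen--Macaulay ideal that is $G$-linked to $\fc$.
\item There is a homomorphism $\theta:L^+\to P/(\bt)P$ with $a_i\mapsto\eps_i$ and $q,\bz\mapsto0$.
\item Let $E$ be self-dual with $(\bt)E=0$, and let $\sigma:P\to E$ be a homomorphism. There is a functional $\Phi$ on $R$, of the same degree as the form on $E$, that vanishes on $(y^3,\bz)$ and satisfies $\Phi(ab)=\la\sigma\theta a,\sigma\theta b\ra$ for all $a,b\in L^+$.
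\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\fa=(a_0,\ldots,a_m)S$. Let $\p\neq\n$ be a homogeneous prime of $S$ containing $\fa$. As $\p$ contains $a_0$ and $a_m$, it contains some $g_j$ and some $f_i$. It has height two, so it contains none of the other $f$'s and $g$'s, and $q\notin\p$. We must have $i\leq j$, since otherwise $a_j\notin\p$. Then $\fa_\p=(f_i,g_j)_\p$ and $b_i\notin\p$.

So $\fa$ has height two and is generically a complete intersection. Up to signs, the $a_i$ are the maximal minors of the bidiagonal matrix of the relations $f_ia_{i-1}=g_ia_i$. By the Hilbert--Burch theorem, $\fa$ is perfect and is minimally generated by the $a_i$. The element $q$ is regular on $S/\fa$.

(1) The elements $a_i$ and $q^2b_j$ are the products of $m$ cyclically consecutive terms of the list $g_1,\ldots,g_m,f_1,\ldots,f_m,q^2$. Up to signs, they are the submaximal Pfaffians of an alternating matrix supported on a cycle of length $2m+1$: label the edges so that every second edge carries the next term of the list. By the first paragraph, these elements generate an $\n$-primary ideal of $S$, which is therefore Gorenstein \cite{BE}. Since $R$ is free over $A[\bt]$ and $\Lambda$ is Gorenstein, $R/G$ is CM and Gorenstein. Moreover $q\notin\fa+q^2S$, and $\overline R$ is free over $\kk[\bt]$. So $q$ is nonzero in $\overline R/G\overline R$, and $\gamma(G)\geq\deg q$.

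(2) The forms $y,p,q$ are a regular sequence in $S$. As $p$ divides $a_i$ for $i\geq1$, we have $G\subsetneq L^+\subseteq\fc$. Hence $L$ is linked to $\fc$, and it is Cohen--Macaulay. Finally, $qL\subseteq G\subseteq\fa R+(q^2,\bz)$, and $q$ is regular modulo $\fa R+(\bz)$. Thus $L\subseteq L^+$.

(3) The elements $a_0,\ldots,a_m,q,\bz$ minimally generate an ideal of $\kk[\bt]$. By flatness they form a $\Lambda$-basis of $L^+/(\bt)L^+$.

(4) We first recall why $\Sym^2\fa\cong\fa^2$ (cf.\ \cite{SV}). Let $0\to F_1\to F_0\to\fa\to0$ be the minimal resolution. The complex
$$0\to\textstyle\bigwedge^2F_1\to F_1\otimes F_0\to\Sym^2F_0$$
has cokernel $\Sym^2\fa$. At primes of height at most two, $\fa$ is a complete intersection or the unit ideal, so the complex is acyclic there and $\Sym^2\fa$ is torsion-free there. By the acyclicity lemma the complex is acyclic. So the associated primes of $\Sym^2\fa$ have height at most two, and $\Sym^2\fa$ is torsion-free. Hence it is isomorphic to $\fa^2$.

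Thus the products $a_ia_j$, $i\leq j$, form a basis of $\fa^2/\n\fa^2$. By \eqref{qlarge} they remain independent modulo $\n\fa^2+qS$. Put $N=\fa^2R+(q,\bz)$ and $N'=\n\fa^2R+(q,\bz)$. By flatness, $N/N'$ is free over $\Lambda$ on these products. Define $\Phi$ on $N$ by
$$\Phi(N')=0,\qquad\Phi(ra_ia_j)=\la r\sigma\eps_i,\sigma\eps_j\ra\quad(r\in R).$$
The ideal $N$ is extended from an ideal of finite colength in $\kk[\bt]$, so $R/N$ is $A$-free. Hence $\Phi$ extends to a homogeneous functional on $R$. It has the required properties, because the form on $E$ is symmetric and $(y^3,\bz)\subseteq N'$.
\end{proof}

We can now prove the main result of this section. The number of generators of the modules involved has no effect on the bound.

\begin{Theorem}\label{Lift}
Let $I,I'$ be proper ideals with $R/I$ and $R/I'$ pure.
\begin{enumerate}[\rm(1)]
\item If $R/I$ is joined to $0$ by $r$ double links of modules, then there is a complete intersection $\fc$ with $\dist(I,\fc)\leq6r+9$.
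\item If $R/I$ is joined to $R/I'$ by $r$ double links of modules, then $\dist(I,I')\leq6r+28$.
\end{enumerate}
\end{Theorem}

\begin{proof}
In case (1) put $I'=I$. Finitely many self-dual modules occur in the given double links. Choose $\bt$ as in Construction \ref{Base} so that it annihilates all of them, as well as $R/I$ and $R/I'$. Choose the $n_i$ so that $\bigoplus_iR(-n_i)$ maps onto each of these self-dual modules. Perform the construction, and twist all modules in the chain by $-s$, so that each becomes a quotient of $P$.

For a surjection $\sigma:P\to M$ onto a pure module annihilated by $\bt$, let $K(\sigma)$ be the kernel of $\sigma\theta:L\to M$. Let $\sigma_I:P\to(R/I)(-s)$ send $\eps_0$ to $1$ and the other $\eps_i$ to $0$.

\smallskip
\emph{Step 1: $\dist(I,K(\sigma_I))\leq8$, and likewise for $I'$.}
Put $\Gamma=(p,q,\bz)\subseteq I$ and $K=\Gamma+yI$. By Lemma \ref{BDL}, $\dist(I,K)\leq2$. The ideal $K$ is the kernel of the map $\fc\to(R/I)(-s)$ with $y\mapsto1$ and $\Gamma\mapsto0$. This map restricts to $\sigma_I\theta$ on $L^+$, so $K(\sigma_I)=K\cap L$.

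We apply Proposition \ref{Six} to the pair $G'=(y^3,p,q,\bz)\subseteq K$, with $U_1=U_2=0$. Take $E_1=0$ and $\Phi_1=0$. Take $E_2=\fc/L$, let $\pi_2:K\to\fc/L$ be the natural map, and let $\Phi_2=F_G$. The module $\fc/L$ is CM. It is self-dual under $F_G(ab)$, because $\fc/G$ and $L/G$ are the orthogonals of each other in $R/G$. We have $\pi_2(G')=E_2$, because $y\in L$.

Hypothesis (1) is clear, and both sides of (2) equal $G'$. For (3) use the sequence $y^3,\bz$, which lies in $G\cap G'$. The inequality holds by \eqref{CIdeg}, since $\deg q\geq3\deg y$. We conclude that $\dist(K,K\cap L)\leq6$.

\smallskip
\emph{Step 2: lifting a double link.}
Let $E_1,E_2$ be self-dual of the same degree and annihilated by $\bt$. Let $U_i\subseteq E_i$ be submodules with $E_i/U_i$ pure, and let $\tau_i:P\to E_i$ be surjections. Write $\sigma_i:P\to E_i/U_i$ for the induced maps. We claim that
\begin{equation}\label{step}
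\tau_1^{-1}(U_1^\perp)=\tau_2^{-1}(U_2^\perp)\quad\Longrightarrow\quad\dist\big(K(\sigma_1),K(\sigma_2)\big)\leq6 .
\end{equation}
This is Proposition \ref{Six} for the pair $G\subseteq L$, with $\pi_i=\tau_i\theta|_L$ and with $\Phi_i$ given by Lemma \ref{BaseLemma}(4). Indeed, $\pi_i(G)=E_i$ because every $a_j$ lies in $G$. Hypothesis (3) holds for the sequence $y^3,\bz$, by Lemma \ref{BaseLemma}(1) and \eqref{qlarge}.

Two surjections from $P$ onto the same module differ by an automorphism of $P$. So if $E$ is a quotient of $P$, every surjection $P\to E/U$ lifts to a surjection $P\to E$. Now consider one of the given double links, say from $E_1/U_1$ to $E_2/U_2$, and any surjection $\sigma_1:P\to E_1/U_1$. Lift $\sigma_1$ to a surjection $\tau_1$ onto $E_1$. Then lift the composite $P\to E_1/U_1^\perp\cong E_2/U_2^\perp$ to a surjection $\tau_2$ onto $E_2$. The hypothesis of \eqref{step} holds for these maps.

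Starting from $\sigma_I$ and repeating, we find a surjection $\sigma$ from $P$ onto the last module of the chain with $\dist(K(\sigma_I),K(\sigma))\leq6r$. In case (1) we have $K(\sigma)=L$, which is linked to $\fc$. The total is $8+6r+1$.

\smallskip
\emph{Step 3: changing the surjection.}
In case (2) we must still compare $\sigma$ with $\sigma_{I'}$. A surjection $P\to(R/I')(-s)$ induces a nonzero linear form on $(P/\m P)_s$, a space of dimension at least two. Suppose first that $\sigma_1,\sigma_2$ are two such surjections whose linear forms are independent. Let $E=\Lambda(-s)$, which is self-dual, and let $U=(I'\Lambda)(-s)$. Lift each $\sigma_i$ to a map $P\to E$. By Nakayama's lemma the resulting map $\tau:P\to E\oplus E$ is surjective.

Let $E_1$ be $E\oplus E$ with the form $\la a,b'\ra+\la b,a'\ra$ on pairs $(a,b),(a',b')$, and let $U_1=U\oplus E$. Let $E_2$ be $E\oplus E$ with the form $\la a,a'\ra+\la b,b'\ra$, and let $U_2=E\oplus U$. Then $U_1^\perp=0\oplus U^\perp=U_2^\perp$. So \eqref{step}, with $\tau_1=\tau_2=\tau$, gives $\dist(K(\sigma_1),K(\sigma_2))\leq6$.

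Passing through a surjection independent of both $\sigma$ and $\sigma_{I'}$, we obtain $\dist(K(\sigma),K(\sigma_{I'}))\leq12$. The total is $8+6r+12+8$.
\end{proof}

\section{Bounding the number of links}\label{Sec4}

By Theorem \ref{Lift}, it remains to find short chains of double links of modules. We call a surjection $X\to M$ of pure modules a \emph{cover} if its kernel is CM and it splits as a map of $A$-modules. Every surjection of CM modules is a cover.

\begin{Lemma}\label{Moves}
Let $\gamma$ be any integer.
\begin{enumerate}[\rm(1)]
\item If $M\approx_\gamma N$ and $M'\approx_\gamma N'$, then $M\oplus M'\approx_\gamma N\oplus N'$.
\item If $T$ is self-dual of degree $\gamma$, then $T\approx_\gamma0$.
\item If $X\to M$ is a cover with kernel $C$, then $X\approx_\gamma M\oplus C$. In particular, $M\approx_\gamma M$ for every pure module $M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
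For (1), take orthogonal sums. For (2), both $T$ and $0$ are linked to $0$.

(3) Choose an admissible sequence $\underline h$ of length $c$ that annihilates $X$, and a free $R/(\underline h)$-module $Q$ mapping onto $M$. Put $E_0=Q\oplus Q^*(-\gamma)$. Let $E_0\to M$ be the given map on $Q$ and zero on the second summand. Call its kernel $U_0$, and lift it to a homomorphism $\varphi:E_0\to X$.

The orthogonal sum $E=E_0\oplus\big(C\oplus C^*(-\gamma)\big)$ is self-dual of degree $\gamma$. It maps onto $X$ by $(e,a,\lambda)\mapsto\varphi(e)+a$, with kernel
$$U=\{(e,-\varphi(e),\lambda):e\in U_0,\ \lambda\in C^*(-\gamma)\}\ \cong\ U_0\oplus C^*(-\gamma).$$
The module $E/U^\perp$ is the image of the map
$$E\longrightarrow U^*(-\gamma)\cong U_0^*(-\gamma)\oplus C,\qquad(e,a,\lambda)\longmapsto\big(\la e,\cdot\,\ra-\lambda\circ\varphi|_{U_0},\ a\big).$$
Since there is an $A$-linear retraction $X\to C$, the functional $\lambda\circ\varphi|_{U_0}$ extends to $E_0$. So the image is $(E_0/U_0^\perp)\oplus C$.

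Thus $X$ is linked in degree $\gamma$ to $(E_0/U_0^\perp)\oplus C$. The same computation for the cover $M\oplus C\to M$, with the same $E_0\to M$, shows that $M\oplus C$ is linked to this module too.
\end{proof}

Let $\mathcal K$ be the Grothendieck group of the CM modules, with respect to short exact sequences, modulo the classes of the self-dual modules of degree $0$ and of degree $1$. If $C$ is CM, then $C\oplus C^*$ and $C(-1)\oplus C^*$ are self-dual of degrees $0$ and $1$. Hence
$$[C^*]=-[C]\qquad\text{and}\qquad[C(-1)]=[C]\qquad\text{in }\mathcal K.$$
Twisting by $-1$ raises the degree of a form by $2$. So every self-dual module, of any degree, has class zero in $\mathcal K$.

\begin{Proposition}\label{Parallel}\leavevmode
\begin{enumerate}[\rm(1)]
\item If $Z$ is CM and $[Z]=0$ in $\mathcal K$, then $Z$ is joined to $0$ by three double links.
\item If $X\to M$ and $X\to N$ are covers whose kernels $C,C'$ have the same class in $\mathcal K$, then $M$ is joined to $N$ by four double links.
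\end{enumerate}
\end{Proposition}

\begin{proof}
We argue as in \cite{Heller}. Suppose $[Z]=0$. In the free abelian group on isomorphism classes of CM modules, write $Z$ as a signed sum of defining relations of $\mathcal K$. Move the negative terms to the other side and take direct sums. By Lemma \ref{Moves}, the two sides of a relation given by an exact sequence, or by a self-dual module of degree $1$, are related by $\approx_1$. So we obtain an isomorphism of CM modules
\begin{equation}\label{Heller}
Z\oplus T\oplus B\ \cong\ T'\oplus B',
\end{equation}
where $T,T'$ are self-dual of degree $0$ and $B\approx_1B'$.

(1) By Lemma \ref{Moves} and \eqref{Heller},
$$Z\ \approx_0\ Z\oplus T\oplus B\oplus B^*\ \cong\ T'\oplus B'\oplus B^*\ \approx_1\ T'\oplus B\oplus B^*\ \approx_0\ 0 .$$

(2) Apply \eqref{Heller} to $Z=C^*\oplus C'$, which has class zero. Put
$$Y=C'^*\oplus Z\oplus T\oplus B\oplus B^*,\qquad Y'=C'^*\oplus T'\oplus B\oplus B^* .$$
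Then $Y\approx_1Y'$, and both $C\oplus Y$ and $C'\oplus Y'$ are self-dual of degree $0$. Therefore
$$M\ \approx_0\ M\oplus C\oplus Y\ \approx_1\ X\oplus Y'\ \approx_0\ N\oplus C'\oplus Y'\ \approx_0\ N.\qedhere$$
\end{proof}

We are ready to answer Question \ref{Q}.

\begin{Theorem}\label{Diameter}
If $I$ and $I'$ are evenly $G$-linked ideals of height $c\geq3$, then $\dist(I,I')\leq54$.
\end{Theorem}

\begin{proof}
Take a chain $I=I_0,I_1,\ldots,I_{2r}=I'$, in which $G_j$ links $I_{j-1}$ to $I_j$. Define its \emph{shift} to be
$$h=\sum_{j=1}^r\big(\gamma(G_{2j})-\gamma(G_{2j-1})\big).$$
Reversing the chain if necessary, we may assume that $h\leq0$. If $h<0$, append the two links of Lemma \ref{BDL} with $\deg u=-h$. By \eqref{CIdeg} they have shift $-h$. So it suffices to prove that $\dist(I,I')\leq52$ when $h=0$. Choose $A$ so that every $R/G_j$ is finite over $A$.

Consider the first two links, and put $\gamma=\gamma(G_1)$ and $h_1=\gamma(G_2)-\gamma$. Let
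$$E=R/G_1\cong(R/G_1)^*(-\gamma),\qquad E'=(R/G_2)(h_1)\cong(R/G_2)^*(-\gamma).$$
Both contain $V=(R/I_1)^*(-\gamma)$, and $E/V=R/I_0$ and $E'/V=(R/I_2)(h_1)$. The pushout $X_1$ of $E$ and $E'$ over $V$ fits into exact sequences
$$0\to E'\to X_1\to R/I_0\to0,\qquad0\to E\to X_1\to(R/I_2)(h_1)\to0 .$$
Since $R/G_2$ is $A$-free, the map $R/G_2\to R/I_1$ lifts to an $A$-linear map $R/G_2\to R/G_1$. Its dual is an $A$-linear map $E\to E'$ that is the identity on $V$. So the first sequence splits over $A$, and by symmetry the second does too. Thus $X_1$ covers both $R/I_0$ and $(R/I_2)(h_1)$, with self-dual kernels.

The same applies to each later pair of links. The pullback of a cover is a cover with the same kernel. A composite of two covers is a cover, whose kernel is an extension of the two kernels. Taking successive pullbacks, we obtain a pure module $X$ that covers both $R/I$ and $(R/I')(h)=R/I'$. Both kernels are iterated extensions of self-dual modules, so they have class zero in $\mathcal K$. By Proposition \ref{Parallel}(2) and Theorem \ref{Lift}(2), $\dist(I,I')\leq6\cdot4+28=52$.
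\end{proof}

For the second main theorem we need the fact that complete intersections generate the relevant Grothendieck group. Results of this kind go back to Claborn--Fossum \cite{CF} and Smoke \cite{Smoke}. We include a proof of the version we use.

\begin{Lemma}\label{Generation}
Let $R=\kk[X_1,\ldots,X_n]$ and $2\leq j\leq n$. The Grothendieck group $\mathcal G_j$ of graded $R$-modules of codimension at least $j$ is generated by the shifts of the modules $R/\fb$, where $\fb$ is a complete intersection of height $j$.
\end{Lemma}

\begin{proof}
We use descending induction on $j$. The group $\mathcal G_n$ is generated by the shifts of $R/\m$. Let $j<n$, and let $\mathcal C\subseteq\mathcal G_j$ be the subgroup in the statement. For a complete intersection $(\fb,g)$ of height $j+1$ we have $[R/(\fb,g)]=[R/\fb]-[(R/\fb)(-\deg g)]$. So by induction $\mathcal C$ contains the image of $\mathcal G_{j+1}$. Modulo this image, shifts act trivially, and a prime filtration shows that the class of a module depends only on its cycle of codimension $j$ in $\mathbb P^{n-1}$.

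It remains to write every such cycle as an integer combination of cycles of complete intersections. By \cite[Ex.~1.9.3]{Fulton}, the cycle group is generated by a linear subspace and the divisors $\operatorname{div}_Y(f/g)$. Here $Y=V(\q)$ is a subvariety of codimension $j-1$, and $f,g\notin\q$ are forms of the same positive degree.

Choose a complete intersection $\Gamma\subseteq\q$ of height $j-1$ with $\Gamma_\q=\q R_\q$. Choose a form $a\notin\q$ lying in all the other minimal primes of $\Gamma$, and a form $b\in\q$ lying in none of them. After multiplying by powers of a general linear form, we may assume that $\deg af=\deg b$. Then $f'=af+b$ and $g'=ag+b$ are regular on $R/\Gamma$. The function $f'/g'$ equals $f/g$ on $Y$, and equals $1$ on the other components of $V(\Gamma)$. By \cite[Lemma~1.7.2]{Fulton}, $\operatorname{div}_Y(f/g)$ is the difference of the cycles of $R/(\Gamma,f')$ and $R/(\Gamma,g')$.
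\end{proof}

\begin{Theorem}\label{Glicci}
Let $R$ be a polynomial ring over $\kk$, and let $I$ be a Cohen--Macaulay ideal of height $c\geq3$. There is a complete intersection $\fc$ with $\dist(I,\fc)\leq27$.
\end{Theorem}

\begin{proof}
By Lemma \ref{Generation}, $[R/I]$ is a combination in $\mathcal G_c$ of classes of shifts of complete intersections of height $c$. This equality is a consequence of finitely many exact sequences. Choose a complete intersection $\fb$ of height $c$ that annihilates all the modules occurring in the equality or in these sequences. Choose $A$ so that $R/\fb$ is finite over $A$. The equality then holds in the Grothendieck group of graded $R/\fb$-modules.

The CM modules over $R/\fb$ are closed under extensions and under kernels of surjections. Every graded $R/\fb$-module has a finite resolution by them, because $A$ is regular. By the resolution theorem \cite[Thm.~II.7.6]{Weibel}, the equality holds in the Grothendieck group of CM modules over $R/\fb$, and hence in $\mathcal K$. Complete intersections are self-dual, so $[R/I]=0$ in $\mathcal K$. Proposition \ref{Parallel}(1) and Theorem \ref{Lift}(1) now give the bound $6\cdot3+9=27$.
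\end{proof}

By \cite{MaN}, the ideals in the next statement are Cohen--Macaulay.

\begin{Corollary}
Let $J$ be the Stanley--Reisner ideal of a matroid, of height at least three. Let $\ell\geq1$, and let $N$ be a squarefree monomial with $N\notin J^{(\ell)}$. Then $J^{(\ell)}:N$ is joined to a complete intersection by at most $27$ homogeneous $G$-links. \qed
\end{Corollary}

We close by showing that the restriction on the height, and the use of Gorenstein ideals with many generators, cannot be avoided.

\begin{Proposition}\label{Sharp}
Let $R=\kk[X_1,\ldots,X_n]$. In this statement let $2\leq c\leq n$, and put
$$I_s=(X_1,X_2)^s+(X_3,\ldots,X_c).$$
Any chain from $I_s$ to a complete intersection, in which each linking ideal has at most $b$ generators, has length at least $(2s-2)/b$. In particular, Theorems \ref{A} and \ref{B} fail, for every constant, if $c=2$ or if only complete intersection links are allowed.
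\end{Proposition}

\begin{proof}
Write $\mu(I)$ for the number of generators of a Cohen--Macaulay ideal $I$, and $r(I)$ for the type of $R/I$. If $G$ links $I$ and $J$, then $J/G$ and $I/G$ are shifts of the canonical modules of $R/I$ and $R/J$. Hence $\mu(J)\leq\mu(G)+r(I)$ and $r(J)\leq\mu(I)$. By symmetry, each link changes $\mu+r$ by at most $b$. This sum equals $2s+c-1$ for $I_s$, and $c+1$ for a complete intersection, which proves the bound.

For the last assertion, note that $I_s$ is obtained from $(X_1,\ldots,X_c)$ by repeated use of Lemma \ref{BDL}, which is valid for $c=2$ as well. Indeed, $I_{s}=(X_1^{s},X_3,\ldots,X_c)+X_2I_{s-1}$. So $I_s$ is evenly linked to a complete intersection by complete intersections. Finally, Gorenstein ideals of height two in $R$ are complete intersections.
\end{proof}

\end{document}
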